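# One disorder, one ground state: the one-dimensional spin glass with long-range interaction

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The subject of this paper is the Ising spin glass on $\mathbb Z$ with formal Hamiltonian

$$H(\sigma)=-\sum_{x<y}J_{xy}\sigma_x\sigma_y,\qquad \sigma_x=\pm1, \tag{1.1}$$

at zero temperature. The couplings $J_{xy}=J_{yx}$ are independent centered Gaussian variables. Their variances satisfy, for some $\alpha>1$ and $K\ge1$,

$$K^{-1}|x-y|^{-2\alpha}\le V_{xy}\le K|x-y|^{-2\alpha}. \tag{1.2}$$

We call such a family $V$ *$K$-admissible*. The case $K=1$ is the model of Kotliar, Anderson and Stein [KAS]. It is frustrated on every scale, and it is widely used to test theories of finite-dimensional spin glasses, with $\alpha$ serving in place of the dimension.

For disjoint $A,B\subset\mathbb Z$, one of them finite, put

$$\Gamma_{A,B}(\sigma)=\sum_{x\in A,\,y\in B}J_{xy}\sigma_x\sigma_y .$$

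Since $\alpha>1$, these series converge absolutely with probability 1. Reversing the spins in a finite set $A$ changes the energy by $2\Gamma_{A,A^c}(\sigma)$.

*Definition* 1.1. A configuration $\sigma$ is a *ground state* if $\Gamma_{A,A^c}(\sigma)\ge0$ for every finite $A$.

Ground states come in pairs $\pm\sigma$, and the basic question is how many pairs there are. Gandolfi, Newman and Stein [GNS] constructed uncountably many for $1/2<\alpha\le1$, where the series above no longer converge absolutely. For $\alpha>3/2$, Read [R] proved that the ground-state metastate is unique and carried by one pair. The metastate records how often different ground states appear in large finite samples. For $1<\alpha\le3/2$ he reduced this statement to a hypothesis on domain wall energies, which he supported by scaling arguments and left open. As far as we know, this is where the problem has remained. The exponents $1$ and $3/2$ also appear in the earlier work at positive temperature [K], [COE], which relies on thermal fluctuations and does not decide the number of ground states.

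We settle the question in the whole range $\alpha>1$. The result covers all ground states, including any that a metastate would not see.

THEOREM 1.1. *Let $\alpha>1$. With probability 1, there are exactly two ground states, $\sigma^*$ and $-\sigma^*$. Up to a global sign, the minimizers in intervals increasing to $\mathbb Z$ converge to $\sigma^*$, for free boundary conditions and for arbitrary fixed ones, even if these depend on the couplings.*

By [GNS], the condition on $\alpha$ is sharp.

Our strategy comes from the work of E, Khanin, Mazel and Sinai on the randomly forced Burgers equation [EKMS]. Their "one force, one solution" principle rests on the observation that a random force is very weak during certain rare time intervals. Across such an interval any two infinite minimizers can be reconnected almost for free ([EKMS], Lemma 3.3), and this forces them to agree. We let the site $x$ play the role of time and look for rare places where the couplings across a cut are very weak.

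Let us explain why this meets an obstacle at $\alpha=3/2$. Two blocks of $n$ spins at distance $n$ interact with an energy of order $n^{1-\alpha}$ in a typical configuration, but of order $n^{3/2-\alpha}$ in the worst one. For $\alpha\le3/2$ the worst-case energies are not summable over dyadic scales, so no cut is weak for all configurations. We have to show that configurations of low energy are too few to realize the worst case.

For finite $\Lambda$, let $H_\Lambda$ be the part of (1.1) with $x,y\in\Lambda$, and define the *excess energy*

$$X_\Lambda(\sigma)=H_\Lambda(\sigma)-\min H_\Lambda\ \ge 0 .$$

Let $w_x$ be standard Gaussian variables, independent of each other and of $J$. For an interval $I\subset\Lambda$, put $w_I(\sigma)=\sum_{x\in I}w_x\sigma_x$ and

$$R_{\Lambda,I}(\delta)=\mathbb E\max_\sigma\,\big[\delta\,w_I(\sigma)-X_\Lambda(\sigma)\big]. \tag{1.3}$$

This is the mean energy gained from a random field of strength $\delta$ on $I$. It is nondecreasing in $\delta\ge0$. A block of $n$ spins at distance $n$ exerts a field of strength about $n^{1/2-\alpha}$.

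THEOREM 1.2. *Let $\alpha>1$ and $a>1-\alpha$. There exists $\gamma>0$ with the following property. For every $K$ there is a constant $C$ such that, for all $K$-admissible $V$, all finite $\Lambda$ and all intervals $I\subset\Lambda$ of $n$ sites,*

$$R_{\Lambda,I}\big(Kn^{1/2-\alpha+\gamma}\big)\le Cn^{a}. \tag{1.4}$$

The exponent cannot be taken below $1-\alpha$, because a global reversal of the minimizer already gains $c\,\delta\sqrt n$.

Droplet theory [BMY], [FH] predicts that, for $1<\alpha<2$, the cheapest excitations of size $n$ cost an energy of order $n^{1-\alpha}$. Theorem 1.2 gives the lower bound in this prediction.

THEOREM 1.3. *Let $\alpha>1$, $\varepsilon>0$, and let $I$ be an interval of $n$ sites. With probability at least $1-Cn^{-\varepsilon/2}$, every finite $A\subset\mathbb Z$ satisfies*

$$\Gamma_{A,A^c}(\sigma^*)\ge n^{-1-\alpha-\varepsilon}\,|I\cap A|\,|I\setminus A| .$$

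We do not prove the matching upper bound on droplet energies, nor a rate of convergence in Theorem 1.1.

Some of our tools have a long history. Convexity of the energy as a function of the disorder is the basis of the Aizenman–Wehr argument [AW] and of its quantitative versions [DHP]. Lemma 2.2 is the comparison behind Chevet's inequality (see [V]). The new step is the induction over scales in Section 3, in which the couplings inside small blocks control the response on a larger scale.

Section 2 collects preliminaries and Section 3 proves Theorem 1.2. In Section 4 we bound the cost of reconnection uniformly over all ground states. Theorems 1.1 and 1.3 are proved in Sections 5 and 6. The letter $C$ denotes constants that may depend on $\alpha$, $K$ and the exponents in the statement at hand, but not on sets or lengths unless indicated.

## 2. The variational inequality and Gaussian comparison

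With probability 1, each $\Gamma_{A,A^c}$ is continuous on $\{\pm1\}^{\mathbb Z}$. Hence every limit point of minimizers in increasing intervals, with free or fixed boundary conditions, is a ground state. In particular, ground states exist.

LEMMA 2.1. *If $\sigma$ is a ground state and $\Lambda$ is finite, then $X_\Lambda(\sigma)\le\Gamma_{\Lambda,\Lambda^c}(\sigma)$.*

*Proof.* Let $\tau$ minimize $H_\Lambda$. Replacing $\sigma$ on $\Lambda$ by $\tau$ or by $-\tau$ does not lower the energy. Average the two inequalities. The interactions of $\pm\tau$ with $\Lambda^c$ cancel, leaving $H_\Lambda(\sigma)-\Gamma_{\Lambda,\Lambda^c}(\sigma)\le\min H_\Lambda$. □

We use three classical facts; see [AT, Chapter 2] and [V, Chapters 7 and 8]. Here $T$ is a finite set, and $\xi,\zeta$ are centered Gaussian processes on $T$.

*Fact* 1 (Sudakov–Fernique). If $\mathbb E(\xi_s-\xi_t)^2\le\mathbb E(\zeta_s-\zeta_t)^2$ for all $s,t$, then $\mathbb E\max(\xi+f)\le\mathbb E\max(\zeta+f)$ for every deterministic function $f$.

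*Fact* 2 (Sudakov, Dudley). If $T$ contains $m$ points with $\mathbb E(\xi_s-\xi_t)^2\ge\rho^2$ for each pair, then $\rho\sqrt{\log m}\le C\,\mathbb E\max\xi$. If $T\subset\mathbb R^n$, and $\mathcal N(\rho)$ is the least number of Euclidean balls of radius $\rho$ that cover $T$, then

$$\mathbb E\max_{t\in T}\langle w,t\rangle\le C\int_0^\infty\sqrt{\log\mathcal N(\rho)}\,d\rho .$$

The constants are absolute.

*Fact* 3 (concentration). An $\eta$-Lipschitz function of a standard Gaussian vector exceeds its mean by $s\ge0$ with probability at most $e^{-s^2/2\eta^2}$.

The next lemma replaces the interaction of two sets by random fields.

LEMMA 2.2. *Let $A,B$ be disjoint finite sets, let $P\subset A\times B$, and put $\Gamma_P(\sigma)=\sum_{(x,y)\in P}J_{xy}\sigma_x\sigma_y$. For $x\in A\cup B$, let $v_x$ be the sum of the variances of those pairs in $P$ that contain $x$. Then for $\theta\ge0$,*

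$$\mathbb E\max_\sigma\big[\Gamma_P-\theta X_A-\theta X_B\big]\le\sum_{S\in\{A,B\}}\mathbb E\max_\sigma\Big[\sum_{x\in S}\sqrt{v_x}\,w_x\sigma_x-\theta X_S\Big].$$

*Proof.* Condition on the couplings inside $A$ and inside $B$. They determine $X_A$ and $X_B$, and are independent of $\Gamma_P$. For spins,

$$(\sigma_x\sigma_y-\sigma_x'\sigma_y')^2\le(\sigma_x-\sigma_x')^2+(\sigma_y-\sigma_y')^2 .$$

By Fact 1 we may therefore replace $\Gamma_P$ by $\sum_{x\in A\cup B}\sqrt{v_x}\,w_x\sigma_x$. The maximum then splits into two. □

## 3. Response to a weak random field

Let $z_{xy}$ be further independent standard Gaussian variables, and put

$$Z_I(\sigma)=\sum_{x<y,\ x,y\in I}z_{xy}\sigma_x\sigma_y .$$

If $|I|=n$ and $\sigma,\sigma'$ differ at $k$ sites of $I$, then

$$\mathbb E\big(w_I(\sigma)-w_I(\sigma')\big)^2=4k,\qquad \mathbb E\big(Z_I(\sigma)-Z_I(\sigma')\big)^2=4k(n-k). \tag{3.1}$$

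Fix a finite $\Lambda$ and regard $\Psi(V)=-\mathbb E\min H_\Lambda$ as a function of the variances. It is smooth when they are all positive. Let $\mathbf 1_I$ be the indicator of the set of pairs in $I$, and define

$$\chi_I(V)=\frac{d}{ds}\Psi(V+s\mathbf 1_I)\Big|_{s=0}=\sum_{x<y,\ x,y\in I}\frac{\partial\Psi}{\partial V_{xy}} .$$

Adding $tZ_I$ to $-H_\Lambda$ has the same effect in law as replacing $V$ by $V+t^2\mathbf 1_I$.

We denote by $(\mathrm P_a)$ the assertion of Theorem 1.2 with $\gamma=0$. Thus $(\mathrm P_a)$ says that for every $K$ there is a $C$ such that $R_{\Lambda,I}(Kn^{1/2-\alpha})\le Cn^a$ for all $K$-admissible $V$ and all $I\subset\Lambda$. The trivial bound $R_{\Lambda,I}(\delta)\le\delta n$ gives $(\mathrm P_{3/2-\alpha})$. We will lower the exponent in finitely many steps.

LEMMA 3.1. *Assume $(\mathrm P_a)$. Then $\chi_I(V)\le Cn^{2\alpha+a}$ for all $K$-admissible $V$ and all intervals $I\subset\Lambda$ of $n$ sites.*

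*Proof.* Put $t_0^2=n^{-2\alpha}/(2K)$ and $V'=V-t_0^2\mathbf 1_I$. Then $V/2\le V'\le V$, so $V'$ is $2K$-admissible. Let $X'_\Lambda$ be the excess energy for the variances $V'$. The function

$$g(t)=\Psi(V'+t^2\mathbf 1_I)-\Psi(V')=\mathbb E\max_\sigma\,[\,tZ_I-X'_\Lambda\,]$$

is convex and nonnegative. Therefore

$$2t_0\chi_I(V)=g'(t_0)\le g(2t_0)/t_0 .$$

By (3.1) and Fact 1, $g(2t_0)$ is at most the response (1.3), computed for $V'$, at $\delta=2t_0\sqrt n\le 2Kn^{1/2-\alpha}$. By $(\mathrm P_a)$ this is at most $Cn^a$. □

Now let $n\ge2$ and $1\le M\le n$, and put $\ell=\lceil n/M\rceil$. Divide $I$ into $M$ intervals $b$, called *blocks*, with $\ell/2\le|b|\le\ell$. Put $Z=\sum_bZ_b$.

The process $Z$ is unchanged when whole blocks are reversed. The next lemma shows that, apart from these $2^M$ reversals, it controls $w_I$.

LEMMA 3.2. *There is an absolute constant $C_1$ such that, for every nonempty deterministic set $T$ of configurations,*

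$$\mathbb E\max_Tw_I\le C_1\sqrt{nM}+C_1\frac{\log n}{\sqrt\ell}\,\mathbb E\max_TZ .$$

*Proof.* We may regard $T$ as a subset of $\{\pm1\}^I$. Write $W=\mathbb E\max_TZ\ge0$. Let $\bar d(\sigma,\sigma')$ be the least Euclidean distance from $\sigma$ to a configuration obtained from $\sigma'$ by reversing some blocks. If $\sigma,\sigma'$ differ at $k_b$ sites of $b$, then

$$\bar d(\sigma,\sigma')^2=4\sum_b\min(k_b,|b|-k_b).$$

By (3.1),

$$\mathbb E\big(Z(\sigma)-Z(\sigma')\big)^2=4\sum_bk_b(|b|-k_b)\ge\frac\ell4\,\bar d(\sigma,\sigma')^2 .$$

Take a maximal subset of $T$ whose points are at mutual $\bar d$-distance at least $\rho$, and let $m$ be its size. Fact 2 gives $\sqrt{\log m}\le CW/(\rho\sqrt\ell)$. The Euclidean balls of radius $\rho$ around these points and their block reversals cover $T$. Hence

$$\sqrt{\log\mathcal N(\rho)}\le\sqrt M+\frac{CW}{\rho\sqrt\ell}.$$

Moreover $\mathcal N(\rho)=\mathcal N(1/2)$ for $\rho\le1/2$, and $\mathcal N(\rho)=1$ for $\rho\ge\sqrt n$. Inserting these bounds into Dudley's integral proves the lemma. □

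LEMMA 3.3. *Assume $(\mathrm P_a)$ for some $a>1-\alpha$. If $V$ is $K$-admissible and $0<2C_1\delta\log n\le\ell^{1/2-\alpha}$, then*

$$R_{\Lambda,I}(\delta)\le C\delta\sqrt{nM}+C\delta^2(\log n)^2M\ell^{2\alpha-1+a}. \tag{3.2}$$

*Proof.* Put $t=2C_1\delta(\log n)/\sqrt\ell$, so that $t\le\ell^{-\alpha}$. Let

$$G=\mathbb E_z\max_\sigma\,[\,tZ-X_\Lambda\,],$$

where only the variables $z_{xy}$ are averaged.

For $0\le s\le t^2$, the family $V^s=V+s\sum_b\mathbf 1_b$ is $(K+1)$-admissible. Applying Lemma 3.1 to each block, we obtain

$$\mathbb EG=\Psi(V^{t^2})-\Psi(V)=\int_0^{t^2}\sum_b\chi_b(V^s)\,ds\le Ct^2M\ell^{2\alpha+a}. \tag{3.3}$$

Next fix $J$, and let $T_u=\{\sigma:X_\Lambda(\sigma)\le u\}$ for $u\ge0$. By the definition of $G$, we have $t\,\mathbb E_z\max_{T_u}Z\le G+u$. Lemma 3.2 and the choice of $t$ then give

$$\delta\,\mathbb E_w\max_{T_u}w_I\le C_1\delta\sqrt{nM}+\tfrac12(G+u). \tag{3.4}$$

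Put $\eta=\delta\sqrt n$. For $j\ge1$, let $\xi_j$ be $\delta\max_{T_{j\eta}}w_I$ minus its mean. This is an $\eta$-Lipschitz function of $w$. If $(j-1)\eta\le X_\Lambda(\sigma)\le j\eta$, then by (3.4),

$$\delta w_I(\sigma)-X_\Lambda(\sigma)\le C_1\delta\sqrt{nM}+\tfrac12G+\eta+(\xi_j-j\eta/2).$$

By Fact 3, $\sum_{j\ge1}\mathbb E_w(\xi_j-j\eta/2)_+\le C\eta$. Maximizing over $\sigma$ and averaging over $w$ and $J$, we get

$$R_{\Lambda,I}(\delta)\le C\delta\sqrt{nM}+\tfrac12\mathbb EG .$$

Together with (3.3), this is (3.2). □

*Proof of Theorem* 1.2. Denote the desired exponent by $a_*>1-\alpha$. Choose $\beta\in(0,1)$ so small that, with $\gamma=\beta(\alpha-1)/8$,

$$1-\alpha+\beta/2+\gamma\le a_* .$$

Suppose that $(\mathrm P_a)$ holds for some $a\ge a_*$. Take $M=\lceil n^\beta\rceil$ and $\delta=Kn^{1/2-\alpha+\gamma}$. Since $\gamma<\beta(\alpha-1/2)$, the condition on $\delta$ in Lemma 3.3 holds for all large $n$. For those $n$,

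$$R_{\Lambda,I}(\delta)\le Cn^{1-\alpha+\beta/2+\gamma}+C(\log n)^2\,n^{a+2\gamma-\beta(2\alpha-2+a)} .$$

As $2\alpha-2+a>\alpha-1$, the right side is at most $Cn^{a'}$, where

$$a'=\max\{a_*,\ a-\beta(\alpha-1)/2\}.$$

The finitely many remaining values of $n$ are covered by the trivial bound.

This proves (1.4) with exponent $a'$, for every $K$. In particular $(\mathrm P_{a'})$ holds, and the argument can be repeated. Starting from $a=\max\{a_*,3/2-\alpha\}$, we reach $a_*$ after finitely many steps. □

## 4. Reconnection of ground states

From now on $\gamma$ is the number given by Theorem 1.2 for $a=0$, decreased if necessary so that $\gamma<1/2$. We first extend the theorem to fields of variable strength.

LEMMA 4.1. *Let a finite set $B$ be a disjoint union of intervals $I_k$ of $n_k$ sites. Let $\theta_k>0$ with $\sum_k\theta_k\le\theta$. Suppose that $\sqrt{v_x}\le K'\theta_kn_k^{1/2-\alpha+\gamma}$ for $x\in I_k$. Then*

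$$\mathbb E\max_\sigma\Big[\sum_{x\in B}\sqrt{v_x}\,w_x\sigma_x-\theta X_B\Big]\le C(K')\,\theta .$$

*Proof.* By Fact 1 we may assume equality in the bound on $v_x$. Since $X_B\ge0$, the left side is then at most

$$\sum_k\theta_k\,R_{B,I_k}\big(K'n_k^{1/2-\alpha+\gamma}\big).$$

Apply Theorem 1.2 with $\max(K,K')$ in place of $K$. □

Fix an integer $N\ge1$ and divide $\mathbb Z$ into the shells

$$B_0=(-N,N],\qquad B_j=(-2^jN,-2^{j-1}N]\cup(2^{j-1}N,2^jN],\quad j\ge1 .$$

Write $X_i=X_{B_i}$ and $\Gamma_{ij}=\Gamma_{B_i,B_j}$. For an integer $1\le r\le N$, let $\Gamma^r_{ij}$ be the part of $\Gamma_{ij}$ coming from pairs with $|x-y|>r$. It equals $\Gamma_{ij}$ when $|i-j|\ge2$. Define

$$\Xi^r_{ij}=\max_\sigma\Big[r^\gamma\,2^{|i-j|/2}\,\Gamma^r_{ij}(\sigma)-X_i(\sigma)-X_j(\sigma)\Big]. \tag{4.1}$$

This is nonnegative, as one sees by taking minimizers in $B_i$ and $B_j$ with a suitable relative sign. Finally, fix $\lambda$ with

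$$\tfrac32-\alpha_0<\lambda<\tfrac12,\qquad\text{where }\alpha_0=\min(\alpha,\tfrac54).$$

LEMMA 4.2. (a) *$\mathbb E\,\Xi^r_{ij}\le C$ for all $i\ne j$ and all $1\le r\le N$.*

(b) *With probability 1, $\sum_i2^{-\lambda i}\sum_{j\ne i}\max_\sigma\Gamma_{ij}<\infty$.*

*Proof.* (a) Let $i<j$ and $\theta=r^{-\gamma}2^{-(j-i)/2}$. By Lemma 2.2, it suffices to verify the hypothesis of Lemma 4.1 on $B_i$ and on $B_j$, with a constant $K'$ independent of $i,j,r,N$.

Suppose first that $j\ge i+2$. The two shells are then at distance at least $2^{j-2}N$, so

$$v_x\le C(2^jN)^{1-2\alpha}\ \text{ on }B_i,\qquad v_x\le C\,2^iN\,(2^jN)^{-2\alpha}\ \text{ on }B_j. \tag{4.2}$$

Each shell consists of at most two intervals. Since $2\alpha-1>1$, on any one of these intervals, of length $n$ say, (4.2) gives

$$\sqrt{v_x}\le C\,2^{-(j-i)/2}n^{1/2-\alpha}.$$

We have $n\ge N\ge r$, so this is at most $C\theta n^{1/2-\alpha+\gamma}$. Take $\theta_k=\theta/2$.

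Suppose now that $j=i+1$. For $x$ in either shell, let $D_x$ be its distance to the other. Then

$$v_x\le C\max(r,D_x)^{1-2\alpha}. \tag{4.3}$$

Put $x$ in class $0$ if $D_x\le r$, and in class $m\ge1$ if $2^{m-1}r<D_x\le2^mr$. In each shell, class $m$ is a union of at most two intervals of length at most $2^mr$. Give these intervals the weight $\theta_k=c\,(2^mr)^{-\gamma}$, with $c=c(\gamma)$ so small that the weights sum to at most $\theta$. By (4.3), and because $1/2-\alpha+\gamma<0$,

$$\sqrt{v_x}\le C\theta_k(2^mr)^{1/2-\alpha+\gamma}\le C\theta_k\,n_k^{1/2-\alpha+\gamma},$$

as required.

(b) Apply Lemma 2.2 with $\theta=0$ and $P=B_i\times B_j$. It gives $\mathbb E\max\Gamma_{ij}\le\sum_x\sqrt{v_x}$. Use (4.2) for nonadjacent shells and $v_x\le CD_x^{1-2\alpha}$ for adjacent ones. For $i<j$ we find

$$\mathbb E\max\Gamma_{ij}\le C_N\,2^{i/2}\,2^{(1-\alpha_0)j}.$$

Hence $\sum_{j\ne i}\mathbb E\max\Gamma_{ij}\le C_N2^{(3/2-\alpha_0)i}$ for every $i$. The series in (b) therefore has finite expectation. □

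The *window* of width $r$ is the set of pairs $x\in B_0$, $y\notin B_0$ with $|x-y|\le r$. It contains $r(r+1)$ pairs, all between $B_0$ and $B_1$. Let $\nu$ be the sum of $|J_{xy}|$ over the window.

The next theorem takes the place of the reconnection lemma of [EKMS]. It shows that a weak window is enough to bring every ground state close to the minimal energy in $B_0$.

THEOREM 4.1. *There are constants $r_0$ and $C$ with the following property. For $r_0\le r\le N$ there is a random variable $\Theta\ge0$, which does not depend on the couplings in the window and satisfies $\mathbb E\Theta\le C$, such that with probability 1 every ground state $\sigma$ obeys*

$$X_{B_0}(\sigma)\le C\nu+r^{-\gamma}\Theta. \tag{4.4}$$

*Proof.* Put $r_{ij}=r$ if $i=0$ or $j=0$, and $r_{ij}=r_0$ otherwise. Write $\Xi_{ij}$ for (4.1) with cutoff $r_{ij}$. Let $\nu_{ij}$ be the sum of $|J_{xy}|$ over the pairs between $B_i$ and $B_j$ at distance at most $r_{ij}$. Then $\nu_{ij}=0$ unless $|i-j|=1$. Also $\nu_{01}=\nu$, and $\mathbb E\nu_{ij}\le C(r_0)$ for $i,j\ge1$.

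Let $\sigma$ be a ground state and write $x_i=X_i(\sigma)$. By Lemma 2.1 and (4.1),

$$x_i\le\sum_{j\ne i}\Gamma_{ij}(\sigma)\le\sum_{j\ne i}\Big[\nu_{ij}+r_{ij}^{-\gamma}\,2^{-|i-j|/2}\big(x_i+x_j+\Xi_{ij}\big)\Big]. \tag{4.5}$$

The first inequality and Lemma 4.2(b) show that $S=\sum_i2^{-\lambda i}x_i$ is finite, simultaneously for all ground states. Set

$$\Theta_1=\sum_{i,j\ge1,\ i\ne j}2^{-\lambda i}\nu_{ij}+\sum_{i\ne j}2^{-\lambda i}\,2^{-|i-j|/2}\,\Xi_{ij}.$$

This variable does not involve the couplings in the window. By Lemma 4.2(a), $\mathbb E\Theta_1\le C(r_0)$.

Multiply (4.5) by $2^{-\lambda i}$ and sum over $i$. Since $\lambda<1/2$, we have $\sum_i2^{-\lambda i}2^{-|i-j|/2}\le C2^{-\lambda j}$. Thus

$$S\le C_2r_0^{-\gamma}S+2\nu+\Theta_1,$$

where $C_2$ depends only on $\lambda$. Fix $r_0$ so that $C_2r_0^{-\gamma}\le1/2$. As $S$ is finite, it follows that $S\le4\nu+2\Theta_1$.

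Now return to (4.5) with $i=0$, where every cutoff equals $r$:

$$x_0\le\nu+r^{-\gamma}(CS+\Theta_1)\le C\nu+Cr^{-\gamma}\Theta_1 .$$

Take $\Theta=C\Theta_1$. □

*Remark.* With $r=r_0$, (4.4) shows that the supremum of $X_{B_0}$ over all ground states has expectation bounded uniformly in $N$. For $\alpha<3/2$, maximizing the boundary interaction over all configurations gives only the bound $N^{3/2-\alpha}$.

## 5. Uniqueness of the ground state

*Proof of Theorem* 1.1. Fix $x\in\mathbb Z$. Let $\mathcal A$ be the event that two ground states give different values to $\sigma_x\sigma_{x+1}$. It is measurable, since ground states are defined by countably many closed conditions on a compact space. We will show that $\mathbb P(\mathcal A)=0$.

Fix $\eta>0$ and $r\ge r_0$, and take $N\ge r$ so large that $x,x+1\in B_0$. Put

$$F=\min_{\sigma_x\sigma_{x+1}=-1}H_{B_0}-\min_{\sigma_x\sigma_{x+1}=1}H_{B_0}.$$

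This is $2J_{x,x+1}$ plus a function of the other couplings inside $B_0$. Hence

$$\mathbb P(|F|\le u)\le Cu\qquad\text{for all }u>0. \tag{5.1}$$

On $\mathcal A$, some ground state has $X_{B_0}(\sigma)\ge|F|$. Theorem 4.1 then gives $|F|\le C\nu+r^{-\gamma}\Theta$.

Let $\mathcal W_N=\{\nu\le\eta\}$ be the event that the window is weak. Both $F$ and $\Theta$ are independent of $\mathcal W_N$. By (5.1) and Markov's inequality,

$$\mathbb P(\mathcal A\mid\mathcal W_N)\le\mathbb P\big(|F|\le(C+1)\eta\big)+\mathbb P\big(\Theta>\eta r^\gamma\big)\le C\eta+\frac{C}{\eta r^\gamma}. \tag{5.2}$$

It remains to remove the conditioning. The window contains $r(r+1)$ couplings, each of variance at most $K$. So $\mathbb P(\mathcal W_N)\ge p$ for some $p=p(r,\eta)>0$ independent of $N$.

Given $\varepsilon>0$, choose an event $\mathcal A'$ that depends on finitely many couplings and satisfies $\mathbb P(\mathcal A\triangle\mathcal A')\le\varepsilon p$. For large $N$ the window contains none of these couplings. Then $\mathcal A'$ is independent of $\mathcal W_N$, and

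$$\mathbb P(\mathcal A)\le\mathbb P(\mathcal A'\mid\mathcal W_N)+\varepsilon\le\mathbb P(\mathcal A\mid\mathcal W_N)+2\varepsilon .$$

Combine this with (5.2), and let $\varepsilon\to0$, then $r\to\infty$, then $\eta\to0$. We obtain $\mathbb P(\mathcal A)=0$.

Thus, with probability 1, all ground states have the same products $\sigma_x\sigma_{x+1}$ for every $x$. They therefore form a single pair $\pm\sigma^*$. The convergence statement follows by compactness, because every limit point of finite-volume minimizers is a ground state. □

In particular, every ground-state metastate is carried by $\pm\sigma^*$, which is the statement left open in [R] for $1<\alpha\le3/2$.

## 6. The energy of large droplets

*Proof of Theorem* 1.3. We first work in a finite interval $\Lambda\supset I$. Let $\tau$ be the minimizer of $H_\Lambda$, which is almost surely unique up to sign, and put $\tilde J_{xy}=J_{xy}\tau_x\tau_y$. Consider the cone

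$$\mathcal C=\Big\{J:\ \sum_{x\in A,\ y\in\Lambda\setminus A}J_{xy}\ge0\ \text{ for all }A\subset\Lambda\Big\}.$$

For each fixed configuration $\sigma$, the map $J_{xy}\mapsto J_{xy}\sigma_x\sigma_y$ preserves the law of $J$. It carries the event $\{\tau=\pm\sigma\}$ onto $\mathcal C$, up to a null set. Hence $\tilde J$ is distributed as $J$ conditioned on $\mathcal C$.

Differentiating $\Psi$ under the expectation gives $\partial\Psi/\partial V_{xy}=\mathbb E\tilde J_{xy}/(2V_{xy})$. Let $m=n^{-1-\alpha-\varepsilon}$, and note that $\mathcal C+m\mathbf 1_I\subset\mathcal C$. Translating the Gaussian density, we find

$$
\begin{aligned}
\mathbb P\big(\tilde J-m\mathbf 1_I\in\mathcal C\big)
&=\mathbb E\exp\Big(-\sum\Big[\frac{m\tilde J_{xy}}{V_{xy}}+\frac{m^2}{2V_{xy}}\Big]\Big)\\
&\ge1-2m\,\chi_I(V)-Km^2n^{2+2\alpha},
\end{aligned}
$$

where the sum runs over the pairs in $I$.

By Theorem 1.2 and Lemma 3.1 with $a=1-\alpha+\varepsilon/2$, we have $\chi_I(V)\le Cn^{1+\alpha+\varepsilon/2}$. The probability above is therefore at least $1-Cn^{-\varepsilon/2}$, uniformly in $\Lambda$. On this event,

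$$\Gamma_{A,\Lambda\setminus A}(\tau)\ge m\,|I\cap A|\,|I\setminus A|\qquad\text{for all }A\subset\Lambda. \tag{6.1}$$

Now take $\Lambda=[-L,L]$. With probability at least $1-Cn^{-\varepsilon/2}$, (6.1) holds for infinitely many $L$. By Theorem 1.1, the minimizers $\tau$ converge to $\sigma^*$ up to sign. Passing to the limit in (6.1) for each finite $A$ proves the theorem. □

## References

[AT] R. J. Adler and J. E. Taylor, *Random Fields and Geometry*, Springer, New York, 2007.

[AW] M. Aizenman and J. Wehr, Rounding effects of quenched randomness on first-order phase transitions, *Comm. Math. Phys.* **130** (1990), 489–528.

[BMY] A. J. Bray, M. A. Moore, and A. P. Young, Lower critical dimension of metallic vector spin-glasses, *Phys. Rev. Lett.* **56** (1986), 2641–2644.

[COE] M. Campanino, E. Olivieri, and A. C. D. van Enter, One dimensional spin glasses with potential decay $1/r^{1+\varepsilon}$. Absence of phase transitions and cluster properties, *Comm. Math. Phys.* **108** (1987), 241–255.

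[DHP] P. Dario, M. Harel, and R. Peled, Quantitative disorder effects in low-dimensional spin systems, *Comm. Math. Phys.* **405** (2024).

[EKMS] W. E, K. Khanin, A. Mazel, and Ya. Sinai, Invariant measures for Burgers equation with stochastic forcing, *Ann. of Math.* **151** (2000), 877–960.

[FH] D. S. Fisher and D. A. Huse, Equilibrium behavior of the spin-glass ordered phase, *Phys. Rev. B* **38** (1988), 386–411.

[GNS] A. Gandolfi, C. M. Newman, and D. L. Stein, Exotic states in long-range spin glasses, *Comm. Math. Phys.* **157** (1993), 371–387.

[K] K. M. Khanin, Absence of phase transitions in one-dimensional long-range spin systems with random Hamiltonian, *Theoret. and Math. Phys.* **43** (1980), 445–449.

[KAS] G. Kotliar, P. W. Anderson, and D. L. Stein, One-dimensional spin-glass model with long-range random interactions, *Phys. Rev. B* **27** (1983), 602–605.

[R] N. Read, Triviality of the ground-state metastate in long-range Ising spin glasses in one dimension, *Phys. Rev. E* **97** (2018), 012134.

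[V] R. Vershynin, *High-Dimensional Probability*, Cambridge Univ. Press, Cambridge, 2018.
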